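\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]

\newcommand{\KK}{\mathbb K}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\wtx}{\tilde X}

\title[Non-archimedean entire curves on surfaces]{Cherry's conjecture for surfaces with infinite fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

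\begin{abstract}
Combining $L^2$ estimates on coverings with the Minimal Model Program for foliations by curves on threefolds, we prove that a smooth projective surface with infinite fundamental group contains a non-archimedean entire curve only if it contains a rational curve. This confirms a conjecture of Cherry for these surfaces, over fields of characteristic zero and arbitrary residue characteristic. The same proof shows that surfaces with nef cotangent bundle contain no such entire curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $\KK$ be an algebraically closed field of characteristic zero, complete for a non-trivial non-archimedean absolute value. The main example is $\CC_p$.

\begin{defi}
An \textbf{entire curve} in a variety $X$ over $\KK$ is a non-constant analytic map $f:\mathbb A^{1,\mathrm{an}}\to X^{\mathrm{an}}$.
\end{defi}

Such maps are much rarer than over $\CC$. There are none in curves of positive genus \cite{Be90}, nor in abelian varieties \cite{Ch94}. Cherry proposed that their existence should be governed by rational curves alone. For surfaces, this reads as follows.

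\begin{conj}[\cite{Ch93}, see also \cite{RV18}]\label{conj}
A smooth projective surface over $\KK$ without rational curves contains no entire curve.
\end{conj}

Several classes of surfaces are treated in \cite{Ch93}, and the difficult case is that of regular surfaces of general type. Most known results start from global differential forms or from a moduli interpretation. Symmetric differentials vanishing on an ample divisor are used in \cite{CR04}, and Garcia-Fritz and Pasten exclude $p$-adic entire curves when the cotangent bundle is semi-ample \cite{GP25}. Moduli spaces of abelian varieties are studied in \cite{JV18,OSZP23}. For complex entire curves, the Green--Griffiths--Lang conjecture has recently been announced for all surfaces \cite{GHX26}. We make no use of that work.

The surface $X$ is defined over an algebraically closed subfield $k_0\subset\KK$ which embeds in $\CC$. We say that $\pi_1(X)$ is infinite if $X(\CC)$ has infinite fundamental group for one such embedding. This holds in particular if the \'etale fundamental group is infinite.

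\begin{thm}\label{main}
Let $X$ be a smooth projective surface over $\KK$ without rational curves. If $\pi_1(X)$ is infinite, or if $\Omega_X$ is nef, then $X$ contains no entire curve.
\end{thm}

The group need not have any infinite linear quotient, and no symmetric differential is assumed to exist. The hypothesis on rational curves is automatic in two situations:

\begin{cor}
A smooth projective surface over $\KK$ contains no entire curve if its cotangent bundle is nef, or if the universal cover of $X(\CC)$ contains no compact curve (for instance if this cover is Stein or contractible).
\end{cor}

\section{Reduction to differential equations of order one}

Let $X$ be as in Theorem \ref{main}, and let $f$ be an entire curve in $X$. The auxiliary varieties used below can be defined over $k_0$, so we check algebraic statements about them over $\CC$. We write $K=K_X$, and $\pi:P=\PP(\Omega_X)\to X$ for the threefold of tangent directions, with tautological class $\xi$. The derivative of $f$ defines a lift $f_1$ to $P$.

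We use two facts. Entire curves lift to finite \'etale covers, by \cite{Lu93}. Every global $1$-form on a projective manifold vanishes along them, by Lemma \ref{taut} below. The second fact, applied to the normalisations of the curves of $X$, shows that $f$ is Zariski dense. We now distinguish three cases.

\medskip
\noindent\textbf{Some finite \'etale cover of $X$ is irregular.} The lift of $f$ is then contracted by the Albanese map, and cannot be Zariski dense.

\medskip
\noindent\textbf{$X$ is not of general type.} Ruled, K3 and Enriques surfaces contain rational curves. So $X$ is abelian, bielliptic or properly elliptic. In the last case no fibre has a rational component, hence $c_2(X)=0$ and $\chi(\cO_X)=0$. Thus $X$ is always irregular, and we are in the first case.

\medskip
\noindent\textbf{$X$ is of general type and all its finite \'etale covers are regular.} Here $K$ is ample. The following condition will replace the missing $1$-forms.

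\begin{defi}\label{many}
We say that $X$ has \textbf{many twisted differentials} if, for some ample line bundle $A$,
$$\limsup_{m\to\infty}\frac1m\,h^0(X,S^m\Omega_X\otimes A)=\infty.$$
\end{defi}

This holds if $\Omega_X$ is nef. Indeed $c_1^2-c_2=\xi^3\geq0$, and
$$\chi(S^m\Omega_X\otimes A)=\frac{m^3}{6}(c_1^2-c_2)+\frac{m^2}{2}(K\cdot A-c_2)+O(m).$$
By Serre duality $h^2\leq h^0$ for large $m$, so it suffices to take $K\cdot A>c_2$. The condition also holds if $\pi_1(X)$ is infinite:

\begin{thm}\label{group}
Let $X$ be a smooth complex projective surface with infinite fundamental group. Then either some finite \'etale cover of $X$ is irregular, or $X$ has many twisted differentials.
\end{thm}

The main step of the proof is the next statement.

\begin{thm}\label{order1}
Let $X$ be a surface of general type without rational curves, having many twisted differentials. Then there is a proper closed subset of $P$ containing the lift $f_1$ of every entire curve $f$.
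\end{thm}

So $f_1$ lies in an irreducible surface of $P$ which dominates $X$. On a resolution of this surface, $f$ is tangent to the tautological foliation. Proposition \ref{leaf} below excludes this, and Theorem \ref{main} follows.

\medskip
We do not prove Conjecture \ref{conj} for the remaining surfaces, which have finite fundamental group and a cotangent bundle that is not nef. Our method needs at least that $\xi$ be pseudo-effective, and so gives nothing for smooth surfaces in $\PP^3$.

\section{Some basic facts on entire curves and foliations}

Pull-backs of divisors are omitted from the notation when no confusion can arise.

\subsection{Heights}

Let $f$ be an entire curve in a projective variety $Y$. Each line bundle $L$ on $Y$ has a height $T_L(r)$, $r\geq1$, defined up to a bounded function. It is additive and functorial in $L$. If $L$ is globally generated and $f$ is given by entire functions $\varphi_i$ without common zero, then $T_L(r)=\log\max|\varphi_i|_r$, where $|\cdot|_r$ is the sup norm on the disc of radius $r$. Thus $T_L\to\infty$ when $L$ is ample.

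For a non-zero meromorphic section $\lambda$ of $f^*L$, Jensen's formula reads
\begin{equation}\label{jensen}
T_L(r)=\sum_{|z|\leq r}\mathrm{ord}_z(\lambda)\log\frac{r}{\max(1,|z|)}-\log\|\lambda\|_r+O(1).
\end{equation}
The norm is taken at the Gauss point of the disc, for a fixed continuous metric on $L$. In particular $T_L$ is bounded below if some section of $L$ does not vanish identically along $f$.

For an ideal sheaf $J$, we denote by $T_J$ the height of the exceptional divisor of its blow-up. It is given by the same formula, with $\mathrm{ord}_zf^*J$ and with the maximum $|J|$ of the absolute values of local generators.

The next lemma is the standard non-archimedean form of McQuillan's tautological inequality (compare \cite{MQ98,CR04}).

\begin{lem}\label{taut}
Let $Y$ be smooth and projective, and let $W\subset\PP(\Omega_Y)$ be a subvariety containing the tangent lift of $f$. Then every section of $\cO_W(m)$, $m>0$, vanishes along this lift.
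\end{lem}

\begin{proof}
Let $H$ be very ample, with coordinates $x_i$. The forms $x_idx_j-x_jdx_i$ generate $\cO(1)\otimes H^2$. Since $|\varphi'|_r\leq|\varphi|_r/r$ for every entire $\varphi$, we get
$$T_{\cO(1)}+2T_H\leq\log\max|\varphi_i\varphi_j'-\varphi_j\varphi_i'|_r+O(1)\leq 2T_H-\log r+O(1).$$
So $T_{\cO(1)}$ is not bounded below.
\end{proof}

\subsection{Foliated surfaces of general type}

We shall use the following part of the classification of Brunella, McQuillan and Mendes.

\begin{thm}[\cite{Br15,MQ08}]\label{class}
Let $\cG$ be a foliation with reduced singularities on a smooth projective surface $Z$ of general type. Then $K_\cG$ is pseudo-effective, its positive part $\cP$ is not numerically trivial, and one of the following holds.
\begin{enumerate}
\item[(a)] $K_\cG$ is big.
\item[(b)] $\cG$ is an isotrivial fibration. There is then a dominant rational map $C\times F\dashrightarrow Z$ from a product of curves, sending the curves $\{c\}\times F$ to leaves, under which $\cP$ pulls back to $K_F$.
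\item[(c)] $Z$ is a resolution of the Baily--Borel compactification $Z^*$ of $\HH^2/\Lambda$, where $\Lambda\subset\mathrm{PSL}_2(\RR)^2$ is an irreducible lattice, and $\cG$ is generated by $\partial/\partial z_1$. Here $\cP$ is the pull-back of the canonical class of the foliation on $Z^*$. The invariant curves, and the curves of $\cP$-degree zero, are contracted in $Z^*$.
\end{enumerate}
\end{thm}

In the rest of this section, $X$ is of general type and has no rational curve. Every rational map from a klt variety to $X$ is therefore a morphism \cite{HM07}.

\begin{lem}\label{surf}
Let $Z$ be a normal projective surface with a foliation $\cG$ and a generically finite morphism $g:Z\to X$. Let $L=K_\cG+E$ be a nef $\QQ$-Cartier divisor with $E\geq0$ and $L^2=0$. If a curve $\Gamma$ is a component of $E$, or is invariant and contracted by $g$, then $L\cdot\Gamma=0$.
\end{lem}

\begin{proof}
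Pass to a resolution on which $\cG$ is reduced. By the negativity lemma, $L=\cP+E'$, where $E'$ is effective and contains the strict transform of $E$. From $L^2=0$ we get $L\cdot E'=L\cdot\cP=0$. This proves the first assertion, and gives $L\equiv c\cP$ by the Hodge index theorem.

We may assume $c>0$, so that we are in case (b) or (c). In case (c), invariant curves have $\cP$-degree zero. In case (b), an invariant curve of positive $\cP$-degree is the image of some $\{c_0\}\times F$. The generically finite morphism $C\times F\to X$ contracts no such curve.
\end{proof}

\subsection{Entire leaves}

\begin{prop}\label{leaf}
Assume that $\pi_1(X)$ is infinite or that $\Omega_X$ is nef. Let $g:Z\to X$ be a generically finite morphism from a smooth projective surface, and $\cG$ a foliation on $Z$. Then no Zariski dense entire curve $f$ in $Z$ is tangent to $\cG$.
\end{prop}

\begin{proof}
After blowing up, $\cG$ is reduced and its direction defines a morphism $Z\to P$. We apply Theorem \ref{class}. In case (b) all leaves are algebraic, and there is nothing to prove.

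\smallskip
\emph{Case (a).} We adapt McQuillan's treatment of reduced singularities \cite{MQ98}. Write $f'=\lambda\partial$, where $\partial$ is a local generator of $\cG$. Then $\lambda$ is a meromorphic section of $f^*K_\cG^{-1}$.

Let $o$ be a singular point of $\cG$, with maximal ideal $\fm$. Choose $\mu$ so that the singular ideal contains $\fm^\mu$ at every such point. There are exactly two formal invariant curves $\hat x=0$ and $\hat y=0$ through $o$. They are smooth and transverse, and we may assume that $\partial\hat x/\hat x$ is a unit. Fix $n$, choose regular functions $x,y$ congruent to $\hat x,\hat y$ modulo $\fm^n$, and put $J=(xy)+\fm^n$ near $o$. This defines an ideal sheaf $J$ on $Z$ of colength $O(n)$.

A pole $z$ of $\lambda$ is mapped to a singular point, and the germ of $f$ at $z$ lies in $\hat x\hat y=0$. The order of the pole is thus at most $\mu\,\mathrm{ord}_zf^*\fm\leq\frac\mu n\,\mathrm{ord}_zf^*J$. We claim that likewise
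$$\log\|\lambda\|_r\leq-\frac\mu n\log|J|_r+O(1).$$
Away from the singular points $\|\lambda\|_r$ is bounded. Near $o$, write $\partial x=ax+b$ with $a(o)\neq0$ and $b\in\fm^n$, and evaluate at the image of the Gauss point. If $|b|<|ax|$, then $|\lambda|=|(x\circ f)'|/|ax|$ is bounded. Otherwise $|x|\leq C|\fm|^n$, so $|J|\leq C|\fm|^n$, whereas $|\lambda|\leq C|\fm|^{-\mu}$. This proves the claim.

Formula \eqref{jensen} now gives $T_{K_\cG}\leq\frac\mu nT_J+O(1)$. Let $H$ be ample. A multiple $O(\sqrt n)H$ has a non-zero section in $J$. Hence $T_{K_\cG}\leq Cn^{-1/2}T_H+O(1)$, with $C$ independent of $n$. For large $n$ this contradicts the bigness of $K_\cG$.

\smallskip
\emph{Case (c).} We first show that $\Lambda$ acts freely. The map $g$ gives a $\Lambda$-invariant holomorphic map $\HH^2\to X$.

Suppose that $\pi_1(X)$ is infinite. The induced morphism $\Lambda\to\pi_1(X)$ has image of finite index, and it kills every element having a fixed point. By Margulis' theorem \cite{Ma91}, non-trivial normal subgroups of $\Lambda$ have finite index. So the morphism is injective and the action is free.

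Suppose that $\Omega_X$ is nef. Since $K_\cG-\xi$ is effective and $\xi$ is nef, we have $\cP=\xi+E$ with $E\geq0$. Over $\HH^2/\Lambda$, the divisor $E$ is defined by the vanishing of $dg(\partial/\partial z_1)$. A non-trivial element of $\Lambda$ acts non-trivially on both factors, so this vector vanishes at any fixed point. Now $\cP^2=0$ gives $\cP\cdot E=0$, so $E$ is contracted in $Z^*$. As $E^2=\xi^2\geq0$, we get $E=0$, and the action is again free.

Replace $Z$ by the minimal resolution of the cusps. The boundary cycles are the only formal invariant curves through their points, so $f$ takes values in $\HH^2/\Lambda$. The lattice $\Lambda$ is arithmetic \cite{Ma91}, so it comes from a quaternion algebra. By \cite[\S6]{Del71}, a finite \'etale cover of $\HH^2/\Lambda$ has a quasi-finite map to a fine moduli space of abelian varieties. Lifting $f$, we obtain an entire curve in this moduli space, and its $p$-adic monodromy is trivial by \cite{Lu93}.

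In residue characteristic $p$, a map from a connected rigid variety to this space with finite $p$-adic monodromy is constant, by the Theorem of the Fixed Part of \cite{JV18}. In residue characteristic zero, \cite{JV18} shows that this space contains no entire curve. In both cases we have a contradiction.
\end{proof}

\section{Fundamental groups and twisted differentials}

We prove Theorem \ref{group}. Let $G=\pi_1(X)$ and let $\wtx$ be the universal cover.

Suppose first that $\wtx$ is covered by compact curves. By \cite{Ca94,Ko93}, $X$ then fibres over a curve, and the fundamental group of the general fibre has finite image in $G$. The quotient of $G$ by this image is the fundamental group of the orbifold base (see \cite[\S4.1]{CC14}). Being infinite, it contains with finite index the fundamental group of a curve of positive genus. So a finite \'etale cover of $X$ is irregular.

An infinite, finitely generated, almost nilpotent group has a subgroup of finite index with infinite abelianisation. It therefore remains to prove the following.

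\begin{prop}\label{nilp}
Assume that some point $x_0\in\wtx$ lies on no compact curve, and that $h^0(S^m\Omega_X\otimes A)=O(m)$ for every ample $A$. Then $G$ is almost nilpotent.
\end{prop}

We follow the method of Napier and Ramachandran \cite{NR98}, which expands $L^2$ sections along a compact subvariety of a covering. We apply it to the diagonal $X\subset Z:=(\wtx\times\wtx)/G$, in order to produce large subsets of $G$ with small difference set.

On a covering of a compact manifold, the value of a holomorphic section at a point is bounded uniformly by its $L^2$ norm on the unit ball around that point. Fix a sufficiently positive hermitian line bundle $L$ on $X$. By the $L^2$ estimates of \cite{Dem82}, both $L$ on $\wtx$ and $L\boxtimes L$ on $Z$ then have \emph{peak sections}: at each point, some section of $L^2$ norm $1$ has pointwise norm at least a fixed $c>0$.

Let $\cH$ be the space of $L^2$ holomorphic sections of $L^2$ on $\wtx$. Let $\cH^t\subset\cH$ consist of those vanishing to order at least $t$ at $x_0$. Put $b_t=\sum|s_j|^2$, where $(s_j)$ is an orthonormal basis of $\cH^t$. The function $b_0$ is bounded below, $b_0-b_t$ tends to zero at infinity, and $b_t$ decreases pointwise to $0$ as $t\to\infty$.

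Fix an open set $U\Subset\wtx$ whose translates cover $\wtx$. For a small $\varepsilon>0$, set
$$E_t=\{\gamma\in G:\ b_t<\varepsilon\text{ at some point of }\gamma U\}.$$
These finite sets increase to $G$. The constants $C$ below depend neither on $t$ nor on $\varepsilon$.

\begin{lem}\label{lower}
We have $t(t-1)\leq C\varepsilon^{-1}|E_t|$.
\end{lem}

\begin{proof}
Let $v$ be a $\bar\partial$-closed $(0,1)$-form with values in $K\otimes L^3$. By \cite{Dem82}, we can solve $\bar\partial u=v$ with $\int|u|^2/b_t\leq C\int|v|^2/b_t$, if the right-hand side is finite. If $v=0$ near $x_0$, then $u$ vanishes to order at least $t-1$ at $x_0$.

The zero set of $b_t$ is a compact analytic set, so $x_0$ is isolated in it. Cutting off polynomials near $x_0$ and correcting them in this way, we see that $L^2$ sections of $K\otimes L^3$ realise all jets of order $t-2$ at $x_0$. Hence the orthogonal complement $Q$ of the sections vanishing to order $t-1$ has dimension $t(t-1)/2$.

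Choose a function $\chi$ with uniformly bounded gradient, equal to $0$ on $E_tU$ and to $1$ outside a set $V$ of volume at most $C|E_t|$. For $s\in Q$, solve $\bar\partial u=s\,\bar\partial\chi$. The holomorphic section $\chi s-u$ vanishes to order $t-1$ at $x_0$, so it is orthogonal to $s$. Therefore
$$\|s\|^2\leq\|(1-\chi)s+u\|^2\leq C\varepsilon^{-1}\int_V|s|^2.$$
Summing over an orthonormal basis of $Q$ gives the result.
\end{proof}

\begin{lem}\label{upper}
If $\varepsilon$ is small enough, then $|E_t^{-1}E_t|\leq Ct^2$.
\end{lem}

\begin{proof}
Let $F$ be the space of $L^2$ sections of $L\boxtimes L$ on $Z$ which vanish to order $2t$ along the diagonal. Its codimension is at most $\sum_{m<2t}h^0(S^m\Omega_X\otimes L^2)\leq Ct^2$.

Let $y,y'$ be points where $b_t<\varepsilon$, and let $p,p'$ be peak sections of $L$ at these points. For $s\in F$ of norm $1$, the section $S=s\cdot(p\boxtimes p')$ on $\wtx\times\wtx$ has norm at most $C$ in the Hilbert tensor product $\cH\otimes\cH$. It vanishes to order $2t$ at $(x_0,x_0)$, so it is orthogonal to $(\cH^t)^\perp\otimes(\cH^t)^\perp$. It is thus the orthogonal sum of an element of $\cH^t\otimes\cH$ and an element of $(\cH^t)^\perp\otimes\cH^t$. This gives $|S(y,y')|^2\leq C\varepsilon$, hence $|s(y,y')|^2\leq C\varepsilon$.

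Compare this with a peak section on $Z$. For small $\varepsilon$, an orthonormal basis $(\sigma_j)$ of $F^\perp$ must satisfy $\sum|\sigma_j(y,y')|^2\geq c^2/2$. For every $\gamma\in E_t^{-1}E_t$, there is such a point in the image of $U\times\gamma U$ in $Z$. The unit neighbourhoods of these images have bounded overlap. Integrating $\sum|\sigma_j|^2$, we find $|E_t^{-1}E_t|\leq C\dim F^\perp$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nilp}]
Fix $\varepsilon$. By the two lemmas, $|E_t^{-1}E_t|/|E_t|$ is bounded. By \cite[Th.~4.6]{Ta08}, $E_t$ is then covered by a bounded number of right translates of an approximate group with bounded constant. By \cite[Th.~1.6]{BGT12}, such an approximate group is covered by a bounded number of cosets of an almost nilpotent subgroup $G_t$.

So $E_t$ meets at most $N$ right cosets of $G_t$, with $N$ independent of $t$. For large $t$, the set $E_t$ contains the ball of radius $N$ for a word metric. This ball meets at least $N+1$ right cosets of any subgroup of infinite index. Hence $G_t$ has finite index.
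\end{proof}

\section{Minimal Model Program for equations of order two}

From now on $X$ is as in Theorem \ref{order1}, and $A$ is a very ample bundle as in Definition \ref{many}. In particular $\xi$ is pseudo-effective. If $\xi$ is big, the theorem follows from Lemma \ref{taut}. \emph{We therefore assume that $\xi$ is not big.}

As in the work of Demailly and El Goul \cite{DEG00}, we first find an equation of order two, and then look for a second equation on the threefold that it defines. They obtain the second equation from inequalities between Chern numbers. We obtain it from the minimal model of the foliation.

\subsection{The first equation}

Let $M_m$ be the moving part of $|m\xi+A|$. It is a free divisor on a smooth birational model $P_m$ of $P$.

\begin{lem}\label{mov}
\begin{enumerate}
\item For every closed subscheme $\Sigma\subset P$ of dimension at most $1$, some $m\xi+A$ has a non-zero section vanishing on $\Sigma$.
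\item Let $P'\to P$ be a smooth birational model, and $\alpha$ a curve class on $P'$ which is non-negative on effective divisors. If $\alpha\cdot\xi=0$, then $\alpha\cdot E=0$ for every exceptional divisor $E$.
\item Along a subsequence, $M_m^2\cdot A/m\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
The first point holds because $h^0(\Sigma,m\xi+A)=O(m)$. It shows that, for every $j$, some $m\xi+A-jE$ is effective. This gives $j\,\alpha\cdot E\leq\alpha\cdot A$, and the second point follows.

Since $\xi$ is not big, $m\xi-A$ has no section. So $H^0(m\xi+A)$ injects into $H^0(S,M_m)$, where $S$ is the preimage of a general curve of $|2A|$. If $H$ is very ample on $P$, then $M_m+H$ is free and big on $S$. Hence
$$h^0(m\xi+A)\leq(M_m+H)^2\cdot S+2=2M_m^2\cdot A+O(m).\qedhere$$
\end{proof}

Let $V\subset T_P$ be the contact distribution, that is, the preimage of $\cO(-\xi)\subset\pi^*T_X$. It has rank two and $c_1(V^*)=K-\xi$. Let $X_2=\PP(V^*)\subset\PP(\Omega_P)$, with tautological class $u$. The tangent lift $f_2$ of $f_1$ lies in $X_2$.

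In local coordinates $(x,y)$ on $X$, we have the fibre coordinates $p=dy/dx$ on $P$ and $F=d^2y/dx^2$ on $X_2$. The section $D=\{F=\infty\}$ has class $u-\xi$, and it contains no $f_2$. Its complement is a torsor over $P$ under the line bundle $3\xi-K$.

\begin{lem}\label{ubig}
The class $u$ is big.
\end{lem}

\begin{proof}
Choose $H$ on $P$ such that $u+H$ and $H-\xi$ are ample. Choose a rational $\delta>0$ such that $K-5\delta A$ is ample. On the fourfold $X_2\times_PP_m$, consider the nef classes
$$N_1=u+H+\delta M_m,\qquad N_2=H-\xi+2\delta A.$$
Expand $N_1^4-4N_1^3N_2$ in powers of $M_m$. The cubic term is $4\delta^3M_m^3\geq0$, and the terms of degree at most one are $O(m)$. The quadratic term is
$$6\delta^2M_m^2\cdot(K+\xi-4\delta A)\geq6\delta^3M_m^2\cdot A.$$
By Lemma \ref{mov}, the total is positive for some $m$. So $N_1-N_2$ is big, by Siu's criterion \cite[Th.~2.2.15]{La04}. Then $u+(1+\delta m)\xi$ is big, and so is $u$, because $u-\xi$ is effective.
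\end{proof}

Let $Y_0\neq D$ be a prime divisor of $X_2$ which dominates $P$. It carries the foliation by curves $\cF$ defined by $dy=p\,dx$ and $dp=F\,dx$.

\begin{prop}\label{big}
On every smooth projective model of $Y_0$, the class $K_\cF$ is big.
\end{prop}

The proof occupies the next two paragraphs.

\subsection{The minimal model}

By McQuillan and Panazzolo \cite{MP13}, any model of $Y_0$ is dominated by a projective model with quotient singularities on which $\cF$ is canonical. On a model lying over $P$, the class $K_\cF-\xi$ is effective, so $K_\cF$ is pseudo-effective. By the theorem of McQuillan and of Cascini and Spicer \cite[Th.~1.2]{CS20}, there is then a minimal model. This is a $\QQ$-factorial klt projective threefold $Y$ on which $\cF$ is canonical and $\cL:=K_\cF$ is nef. Since $X$ has no rational curve, the map $g:Y\to X$ is a morphism.

It suffices to prove that $\cL$ is big. \emph{We assume by contradiction that $\cL^3=0$}, and call a class $a$ \emph{null} if $\cL^2\cdot a=0$.

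Locally on $Y$, after a cover which is \'etale in codimension one, $\cF$ is generated by a derivation $\partial$, and any given divisor becomes Cartier. We compute on these covers; suitable powers of the sections so obtained descend. Let $Z\subset Y$ be a prime divisor, with normalisation $Z^\nu$. We have the usual adjunction formulas.
\begin{enumerate}
\item[(A1)] If $Z$ is not invariant, then $(\cL+Z)|_{Z^\nu}$ is $\QQ$-effective. A section is given by $\partial h$, where $h$ is a local equation of $Z$.
\item[(A2)] If $Z$ is invariant, then $\partial$ lifts to the normalisation and defines a foliation $\cG$ there. We have $\cL|_{Z^\nu}=K_\cG+E$, where $E\geq0$ is the zero divisor of $\partial$.
\item[(A3)] Suppose moreover that $g(Z)$ is a curve, with normalisation $\tilde C$ and local parameter $t$, and that $g$ does not contract the leaves. Then $\cL|_{Z^\nu}=K_{\tilde C}+E'$, where $E'\geq0$ is the zero divisor of $\partial t$. Here $K_{\tilde C}$ is nef, as $\tilde C$ is not rational.
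\end{enumerate}

By flattening, choose a normal model $Y'$ which dominates $Y$ and $Y_0$, and has a finite morphism $\rho:Y'\to P'$ to a smooth birational model $P'\to P$. On $Y'$ we have
$$\cL=\xi+\Delta,$$
where the effective $\QQ$-divisor $\Delta$ is defined by the ideal $(\partial x,\partial y)$. The Wronskian $w=\partial x\,\partial^2y-\partial y\,\partial^2x$ is regular, and $F=w/(\partial x)^3$. Therefore
\begin{equation}\label{D}
D\leq3\Delta\quad\text{on }Y'.
\end{equation}
As $\xi$ is pseudo-effective, $\xi$ and all components of $\Delta$ and of $D$ are null.

The bundle $\Omega_X$ has positive degree on a general curve of $|A|$. So $\xi$, and hence $\cL$, is big on the preimage of this curve. Thus
\begin{equation}\label{pos}
\cL^2\cdot A>0.
\end{equation}

Let $W$ be the divisor $Y_0\cap D$, viewed in $D\simeq P$. It is the push-forward of $D|_{Y'}$.

\begin{lem}\label{deg1}
The map $Y_0\to P$ is birational.
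\end{lem}

\begin{proof}
We may assume that $P_m$ dominates $P'$. Let $H'$ be ample on $P'$, and put $b_m=M_m^2\cdot H'$. Along a subsequence $b_m/m\to\infty$, and the push-forwards of $M_m^2/b_m$ converge to a non-zero curve class $\alpha$ on $P'$. This class is non-negative on effective divisors.

On a common model, $M_m$ and $m\cL+A$ are nef, and $m\cL+A-M_m$ is effective. So $M_m^2\cdot\cL\leq(m\cL+A)^2\cdot\cL=O(m)$. Since $\rho$ is finite, the projection formula gives $\alpha\cdot\rho_*\cL=0$. By \eqref{D}, we get $\alpha\cdot\xi=\alpha\cdot\rho_*D=0$. Lemma \ref{mov} then gives $\alpha\cdot W=0$. Moreover $\alpha\cdot K>0$, because $\xi+cK$ is big for large $c$.

Let $e$ be the degree of $Y_0$ over $P$. Then $Y_0$ is defined by a polynomial of degree $e$ in $F$, whose leading coefficient is an equation of $W$. Its discriminant is a non-zero section of $(2e-2)W+e(e-1)(3\xi-K)$. Intersecting with $\alpha$, we find $e=1$.
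\end{proof}

So $Y'=P'$, and $\cF$ is given by an equation $y''=F(x,y,y')$ with polar divisor $W$. By Lemma \ref{mov} applied to $\cL^2$, the exceptional divisors of $Y'\to P$ are null. Hence the whole preimage of $W$ is null.

\begin{lem}\label{vert}
No component of $W$ dominates $X$.
\end{lem}

\begin{proof}
Let $Z$ be such a component, of multiplicity $d$. Since it dominates $X$, it is also a divisor of $Y$, with local equation $h$. At its generic point we can take $\partial=h^d(\partial_x+p\,\partial_y)+F_0\partial_p$, with $F_0$ a unit. So $Z$ is not invariant, $h^d$ divides $\partial x$ and $\partial y$, and $w$ has order exactly $2d$ along $Z$.

Multiplying $\partial$ by a unit multiplies $w$ by its cube. A change of coordinates on $X$ multiplies $w$ by the Jacobian and adds a cubic form in $(\partial x,\partial y)$, which is divisible by $h^{3d}$. So $w/h^{2d}$ defines a non-zero section of $(3\cL-K-2dZ)|_{Z^\nu}$.

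By (A1), the class $(3+2d)\cL-K$ is then $\QQ$-effective on $Z^\nu$. As $K$ is big on $Z^\nu$, so is $\cL$. This contradicts $\cL^2\cdot Z=0$.
\end{proof}

Thus $F$ has no pole on a general fibre of $\pi$, in either of the two affine charts. It is therefore a polynomial of degree at most three in $p$. In other words, $\cF$ is the geodesic foliation of a meromorphic projective connection. We denote by $B\subset X$ its reduced polar curve, so that $W$ has support $\pi^{-1}(B)$.

\subsection{The poles of the projective connection}

Since $\cF$ is canonical on $Y$, the push-forward of $\Delta$ to $P$ is at most $W$. By \eqref{D}, it equals $\pi^*B'$ for an effective $\QQ$-divisor $B'$ with support $B$. As $\Delta$ is nef over $P$, the negativity lemma shows that $\Delta$ lies over $B$. Put
\begin{equation}\label{beta}
\beta:=g_*(\cL^2)=K+B'+g_*(\cL\cdot\Delta).
\end{equation}
All divisors over $B$ are null, so $\beta$ is orthogonal to the components of $B$. By \eqref{pos}, we get $\beta^2=\beta\cdot K>0$.

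Consider the form $q(a,b)=\cL\cdot a\cdot b$ on $N^1(Y)_\RR$. By the Hodge index theorem it has at most one positive eigenvalue. The vector $\cL$ is isotropic, and is not in the kernel by \eqref{pos}. Consequently:
\begin{enumerate}
\item[(H1)] If $a$ is null and $q(a,a)\geq0$, then $q(a,\cdot)$ is a multiple of $q(\cL,\cdot)$. In particular it vanishes on all null classes.
\end{enumerate}
If $a$ is supported over $B$, then $q(a,\beta)=0$, whereas $q(\cL,\beta)=\beta^2>0$. The multiple is then zero. Call a prime divisor $Z\subset Y$ \emph{essential} if $\cL|_Z\not\equiv0$. We obtain:
\begin{enumerate}
\item[(H2)] An effective $\RR$-divisor $a$ over $B$ with $q(a,a)\geq0$ has no essential component. In particular, by (A1), every essential divisor over $B$ is invariant.
\end{enumerate}

Let $\Delta_Y$ be the push-forward of $\Delta$ to $Y$.

\begin{lem}\label{iness}
No component of $\Delta_Y$ is essential.
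\end{lem}

\begin{proof}
The class $\cL-\Delta_Y$ is the push-forward of $\xi$, so it is pseudo-effective. Write it as $R+N$, where $N$ is an effective $\RR$-divisor and $R$ is a limit of movable classes \cite{Na04}. The class $R$ and the components of $N$ are null, and $q(R,R)\geq0$. By (H1), $q(N+\Delta_Y,\cdot)$ vanishes on null classes.

We claim that $q(Z,Z')=0$ whenever $Z'$ is a component of $\Delta_Y$ and $Z$ is a null prime divisor not contained in $\Delta_Y$. Granting this, let $a$ be the part of $N+\Delta_Y$ supported on $\Delta_Y$. Then $q(a,a)=q(a,N+\Delta_Y)=0$, and (H2) gives the lemma.

If $Z$ is not invariant, the claim follows from (A1) and (H1). Suppose that $Z$ is invariant, and that a curve $\Gamma\subset Z\cap Z'$ has $\cL\cdot\Gamma>0$. Then $Z'$ is essential, hence invariant. So the ideal of $\Gamma$ is stable under $\partial$, and $\partial x=\partial y=0$ along $\Gamma$. The same holds for a curve over $\Gamma$ in $Z^\nu$, which we still call $\Gamma$.

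Since $Z\not\subset\Delta_Y$, the map $g$ does not contract the general leaf of $Z$. Two cases remain.

If $g(Z)$ is a curve, then $\partial t$ vanishes along $\Gamma$, whether or not $\Gamma$ dominates this curve. So (A3) gives $\cL^2\cdot Z\geq\cL\cdot E'>0$, although $Z$ is null.

If $g(Z)=X$, then either $\Gamma$ is a component of the divisor $E$ of (A2), or it is $\cG$-invariant and contracted by $g$. Lemma \ref{surf} then gives $\cL\cdot\Gamma=0$, which is again a contradiction.
\end{proof}

It follows that $g_*(\cL\cdot\Delta)=0$, and so $\beta=K+B'$.

Let $C$ be a component of $B$. The class $\cL$ has degree one on the general fibre of $g$. So there is a prime divisor $Z\subset Y$ dominating $C$ such that $\cL$ has positive degree on the fibres of $Z\to C$. We say that such a divisor \emph{carries $C$}. It is essential, hence invariant and not contained in $\Delta_Y$.

\begin{lem}\label{ell}
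The curve $B$ is a disjoint union of smooth elliptic curves, and $B'=B$.
\end{lem}

\begin{proof}
Let $Z$ carry $C$. In (A3), the equality $\cL^2\cdot Z=0$ forces $\tilde C$ to have genus one and $\cL\cdot E'=0$.

Let $c\in\tilde C$, and let $h$ be a local equation of $B$ at its image. Choose a component $\Gamma$ of the fibre of $Z^\nu$ over $c$ with $\cL\cdot\Gamma>0$, and a general point $o\in\Gamma$. Then $\partial t\neq0$ at $o$. Every component of $g^*B$ through the image of $o$ contains the image of $\Gamma$. It is thus essential, hence invariant. So $\partial h/h$ is holomorphic there.

On the local cover of $Y$, take a holomorphic arc through the image of $o$ which is not contained in $h=0$. Move it by the flow of $\partial$ and project to $X$. We obtain a holomorphic map $\Phi(\tau,\epsilon)$ from a bidisc to $X$ such that $\Phi(\cdot,0)$ is the normalisation of the branch $c$, and $h\circ\Phi=\epsilon^k\cdot(\text{unit})$ with $k\geq1$.

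Let $\omega=dx\wedge dy/h$. The form $\Phi^*\omega$ has poles only along $\epsilon=0$. For $\tau\neq0$, the pole is simple and its residue is $k$ times the pull-back of $\mathrm{Res}_B\,\omega$. So this pull-back is holomorphic at $\tau=0$. At a singular point of a reduced plane curve, however, $\mathrm{Res}_B\,\omega$ has a pole on every branch. Hence $B$ is smooth.

Finally $(K+B')\cdot C=0$ and $K\cdot C=-C^2>0$. So $C$ has coefficient one in $B'$.
\end{proof}

Let $P_B=\PP(\Omega_X(\log B))$, with tautological class $\xi_B$. Where $B=\{y=0\}$, it has the fibre coordinate $s=p/y$. Replace $Y'$ by a smooth model which also dominates $P_B$. Then $\xi_B=\xi+E_0$ on $Y'$, where $E_0$ is effective and lies over $B$.

\begin{lem}\label{log}
In the coordinates $(x,\log y)$, the equation of $\cF$ is a cubic whose coefficients are holomorphic functions of $(x,y)$.
\end{lem}

\begin{proof}
Let $Z$ carry a component $C$ of $B$. Since $Z$ is invariant and not contained in $\Delta_Y$, the function $\partial y/y$ is regular and $\partial x$ is a unit at its generic point. So $Z$ is not a component of $E_0$.

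Let $S\subset Y'$ be the preimage of a general curve of $|A|$. On $S$ we get $\cL\cdot E_0=\cL\cdot\Delta=0$, and hence
$$\cL\cdot\xi_B=\cL^2=(K+B)\cdot A=\xi_B^2.$$
By the Hodge index theorem, $\cL\equiv\xi_B$ on $S$. So $\xi_B$ has positive degree on the fibres of $Z\to C$, and $Z$ is the divisor of $P_B$ lying over $C$.

Consequently $ds/dx=(\partial s)/(\partial x)$ is regular at the generic point of this divisor. This function equals $F(x,y,ys)/y-s^2$, a polynomial of degree at most three in $s$. Its coefficients are therefore holomorphic.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{big}]
By Lemmas \ref{ell} and \ref{log}, Proposition \ref{chern} of the appendix applies. It gives $\bar c_1^2=3\bar c_2$ for the Chern classes of $\Omega_X(\log B)$. Since $\bar c_1=\beta$ is nef and big, we have $\bar c_1^2-\bar c_2>0$. So $\xi_B$ is big, by Riemann--Roch and Serre duality. But $\xi_B=\xi+E_0$ is null, and this contradicts \eqref{pos}.
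\end{proof}

\subsection{The second equation and the proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{order1}]
By Lemmas \ref{taut} and \ref{ubig}, all the curves $f_2$ lie in a fixed divisor of $X_2$. It is enough to treat those lying in a component $Y_0\neq D$ which dominates $P$.

Let $Y_1\to Y_0$ be a resolution, and let $\mathfrak a$ be the singular ideal of $\cF$ on $Y_1$. The closure $Y_2\subset\PP(\Omega_{Y_1})$ of the section defined by $\cF$ is the blow-up of $\mathfrak a$. Its tautological class is $u'=K_\cF-E$, where $E$ is the exceptional divisor. The differential of $Y_1\to X$ shows that $u'-\xi$ is effective.

By Proposition \ref{big}, the class $jK_\cF-A$ is big for some $j$. The zero set of $\mathfrak a$ has dimension at most one. So Lemma \ref{mov} gives an $m$ such that $m\xi+A-jE$ is effective on $Y_2$. Adding these two classes, we see that $ju'+m\xi$ is big. Hence $u'$ is big.

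Apart from those lying in a fixed proper closed subset of $Y_0$, the curves $f_2$ lift to $Y_1$ and have their tangent lift in $Y_2$. By Lemma \ref{taut}, they all lie in a fixed proper closed subset of $Y_0$. Its image in $P$ has dimension at most two, as required.
\end{proof}

By the reduction of Section 2, this completes the proof of Theorem \ref{main}.

\appendix

\section{Logarithmic projective connections}

For $B=\emptyset$, the following identity is that of Kobayashi and Ochiai \cite{KO80}. We give a proof of the version used above.

\begin{prop}\label{chern}
Let $B$ be a disjoint union of smooth elliptic curves in a smooth projective surface $X$. Suppose that $X\setminus B$ has a holomorphic projective connection. Suppose also that, near $B=\{y=0\}$, its equation in the coordinates $(x,\log y)$ has coefficients holomorphic in $(x,y)$. Then $\mathcal E=\Omega_X(\log B)$ satisfies $c_1(\mathcal E)^2=3c_2(\mathcal E)$.
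\end{prop}

\begin{proof}
Let $(z_1,z_2)$ be $(x,y)$ away from $B$, and $(x,\log y)$ near $B$. The equation is that of the geodesics of a unique torsion-free connection $\nabla$ preserving $dz_1\wedge dz_2$. Its Christoffel symbols and its Ricci tensor $R_{ij}$ are holomorphic in $(x,y)$.

Let $\theta$ be a local cube root of $\det\mathcal E^*$. Let $J$ be its bundle of logarithmic $1$-jets, which is an extension of $\theta$ by $\mathcal E\otimes\theta$. The formula
$$(\sigma,\mu_j)\longmapsto(\nabla_i\sigma-\mu_i,\ \nabla_i\mu_j+R_{ij}\sigma)$$
defines the Cartan--Thomas connection on $J$. It is independent of the coordinates \cite{BEG94}, and it has logarithmic poles along $B$. Since $\theta$ is determined up to cube roots of unity, $\mathcal W=\mathrm{End}(J)$ is a vector bundle on $X$ with a logarithmic connection. It has $c_1(\mathcal W)=0$ and $c_2(\mathcal W)=6c_2(\mathcal E)-2c_1(\mathcal E)^2$.

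Up to sign, the Atiyah class $a(\mathcal W)$ is the image of the residue under the coboundary of $0\to\Omega_X\to\mathcal E\to\cO_B\to0$. Hence $\mathrm{tr}\,a(\mathcal W)^2$ is, up to sign, the image of $\mathrm{tr}(\mathrm{Res}\circ a(\mathcal W|_B))$ under the coboundary of $0\to K\to K(B)\to K_B\to0$.

Since $K_B$ is trivial, $\mathcal E|_B$ and $\mathcal W|_B$ are successive extensions of trivial line bundles. All direct summands of $\mathcal W|_B$ therefore have degree zero, and $a(\mathcal W|_B)=0$ by Weil's criterion. So $c_2(\mathcal W)=0$.
\end{proof}

\end{document}
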